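\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Non-existence of global solutions of the inelastic Boltzmann equation via collapse to a point mass}
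\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the DiPerna--Lions existence theorem fails for inelastic hard spheres in $\R^3$, for every restitution coefficient in $(0,1)$. There are smooth, compactly supported data which admit no global mild or renormalized solution that conserves mass and satisfies the energy inequality. Such data are dense among the data of finite mass and energy, and they can be arbitrarily small in $B^s_{1,1}L^1_v$ for every $s$ below the critical value $2$. The cause is a collapse in which an arbitrarily large fraction of the mass reaches a single point in finite time.
\end{abstract}

\noindent{\small\textbf{MSC 2020}: 35Q20, 35B44, 76T25}

\tableofcontents

\section{Introduction}
The subject of this paper is the initial value problem
\begin{align}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0,x,v)=f^0(x,v),\qquad x,v\in\R^3,\tag{IVP}\label{IVP}
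\end{align}
for hard spheres with a constant restitution coefficient $\alpha\in(0,1]$. Two spheres with velocities $v,u$ leave a collision with the velocities
\[
v^*=v-\beta[\omega\cdot(v-u)]\omega,\qquad u^*=u+\beta[\omega\cdot(v-u)]\omega,\qquad\beta:=\tfrac{1+\alpha}2,
\]
where $\omega$ runs through a hemisphere $S^2_+$. We use the symmetric bilinear operator
\[
Q(f,g)=Q^+(f,g)-\tfrac12\big(fL(g)+gL(f)\big),\qquad L(g)(v)=\int_{\R^3}|v-u|g(u)\d u,
\]
whose gain term is defined by
\[
\int_{\R^3}Q^+(f,g)\varphi\d v=\frac1{2\pi}\int_{\R^6}\int_{S^2_+}f(v)g(u)\,|\omega\cdot(v-u)|\big(\varphi(v^*)+\varphi(u^*)\big)\d\omega\d u\d v.
\]
For $\alpha=1$ this is the classical Boltzmann equation. For $\alpha<1$ it is the basic kinetic model of a granular gas.

Niesdroy \cite{N} proved for $\alpha=1$ that data which are small in the scaling-critical space $B^2_{1,1}L^1_v$ generate unique global solutions. Here the Besov norm is taken in $x$ and then integrated in $v$. Behind such results lies the question of what happens without smallness. For $\alpha=1$, DiPerna and Lions \cite{DL} obtain global weak solutions, because the entropy prevents concentration. For $\alpha<1$ there is no $H$-theorem, and global existence for large data has remained open, see the surveys \cite{V,CHMR}.

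We give a negative answer for every $\alpha\in(0,1)$. By a \emph{mild solution} we mean a nonnegative function which solves \eqref{IVP} along almost every characteristic, conserves mass and satisfies the energy inequality
\begin{align}\label{energy}
\iint|v|^2f(t)\d x\d v+\frac{1-\alpha^2}8\int_0^t\!\iiint|v-u|^3f(v)f(u)\d u\d v\d x\d t'\le\iint|v|^2f^0\d x\d v.
\end{align}
No regularity or boundedness is required, see Definition~\ref{def_mild}.

\begin{thm}[Non-existence of global solutions]\label{thm_non}
Let $0<\alpha<1$ and $\varepsilon>0$. Let $\mathcal E$ be the set of nonnegative $f^0\in C_c^\infty(\R^6)$ for which \eqref{IVP} has no mild solution on $[0,\varepsilon]$.
\begin{enumerate}
\item $\mathcal E$ is dense in the cone of nonnegative functions in $L^1((1+|v|^2)\d x\d v)$.
\item For every $0<s<2$ there is $f^0\in\mathcal E$ with
\[
\norm{f^0}_{B^s_{1,1}L^1_v}+\norm{(1+|v|^2)f^0}_{L^1}+\norm{f^0}_{L^\infty}<\varepsilon.
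\]
\end{enumerate}
\end{thm}

This follows from a weak--strong uniqueness principle and the next theorem. In its statement, $G$ is the profile of a homogeneous cooling state of mass one, see Theorem~\ref{thm_MM}.

\begin{thm}[Collapse to a point mass]\label{thm_col}
Let $0<\alpha<1$ and $\varepsilon>0$, and let $g\in C_c^\infty(\R^6)$ be nonnegative and vanish for $|x|\le1$. There are $T\in(0,\varepsilon)$ and a nonnegative $f^{\rm c}\in C_c^\infty(\{|x|<1\}\times\R^3)$ with
\[
\iint f^{\rm c}\d x\d v\le\frac{4\pi}3+\varepsilon,\qquad\iint(1+|v|^2)f^{\rm c}\d x\d v\le C(\alpha),
\]
such that \eqref{IVP} with $f^0=f^{\rm c}+g$ has a nonnegative solution $f\in C^\infty([0,T),\mathcal S(\R^6))$ with the following properties as $\tau:=T-t\to0$.
\begin{enumerate}[(i)]
\item \emph{Profile.} For every $J$,
\[
\sup_{|x|\le\tau}\int_{\R^3}(1+|\eta|^2)\Big|\tau^9f\Big(t,x,-\frac x\tau+\tau^2\eta\Big)-G(\eta)\Big|\d\eta=O(\tau^J).
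\]
\item \emph{Concentration.} The mass of $f(t)$ in $\{|x|\le\tau,\ |v|\le2\}$ tends to $\frac{4\pi}3$.
\end{enumerate}
\end{thm}

In the ball $|x|\le\tau$ the density thus grows like $\tau^{-3}$ and the temperature decays like $\tau^4$. For $g=0$, all of the mass except at most $\varepsilon$ ends in a Dirac measure.

\begin{remark}
The collision law enters the bilinear estimates of \cite{N} only through the bound
\[
\int\norm{Q^+(f,g)(\cdot,v)}\d v\lesssim\iint|v-u|\,\norm{f(\cdot,v)g(\cdot,u)}\d u\d v
\]
for a norm in $x$. By Minkowski's inequality this holds for every $\alpha$, so the small-data theorem at $s=2$ carries over to $\alpha<1$. Theorem~\ref{thm_non} shows that for $\alpha<1$ the exponent $2$ cannot be lowered, even if one asks only for existence.
\end{remark}

\begin{remark}
The data in Theorem~\ref{thm_col} are specially prepared, and we do not claim that the collapse is stable. The proof needs $\alpha<1$. It does not decide whether smooth solutions of the elastic equation stay smooth.
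\end{remark}

Our starting point is the function
\begin{align}\label{exact}
\tau^{-9}G\Big(\frac{\tau v+x}{\tau^3}\Big).
\end{align}
It is an exact solution of infinite mass, obtained from the cooling state by Nikol'skii's classical change of variables for uniform dilations. It cannot simply be cut off. A perturbation of the mean velocity grows like $\tau^{-3}$ relative to the thermal speed, and information travels with unbounded speed. Nor can the equation be solved backward in time, because the collision frequency is unbounded.

We first attach to \eqref{exact} a transition layer, in which the compression stops being isotropic. This gives an approximate solution of finite mass whose error vanishes to infinite order at the singularity. We then remove the error by integrating the slow particles backward from the collapse time and the fast particles forward from the initial time. The two groups are separated where the collision frequency equals the decay rate of the correction. Since this rate can be taken arbitrarily large, no stability property of $G$ is needed.

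\subsection{Comments on the literature}
For $\alpha<1$, global solutions of spatially inhomogeneous problems are known near vacuum (Alonso \cite{A}), for one-dimensional models (Benedetto and Pulvirenti \cite{BP}), and near homogeneous states for weak inelasticity (Tristani \cite{Tr} with a heat bath, Alonso, Lods and Tristani \cite{ALT} in a hydrodynamic regime). Mischler and Mouhot constructed the cooling state for all $\alpha\in(0,1)$ in \cite{MM06} and proved its stability for $\alpha$ close to $1$ in \cite{MM09}. We use only its existence.

Density singularities have been studied in granular hydrodynamics. Efrati, Livne and Meerson \cite{ELM} identified flow by inertia as a mechanism for them, and our solutions follow such a flow. Exact singular solutions were found by Fouxon, Meerson, Assaf and Livne \cite{FMAL}, see also \cite{KLM,Ro}. Carrillo, Shu, Wang and Xu \cite{CSWX} investigated blow-up for a simplified granular kinetic equation numerically and heuristically. We know of no earlier proof that solutions of \eqref{IVP} form point masses, or that weak solutions fail to exist.

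For elastic collisions, singularities were recently constructed for potentials of order $\sqrt3<\gamma\le2$, by Bedrossian et al.\ \cite{B+} for the Landau equation and by Jiang et al.\ \cite{J+} for the cutoff Boltzmann equation. These works rest on imploding Euler flows and do not reach hard spheres. In both, $f$ stays bounded. For elastic hard spheres in one space dimension, Zhu \cite{Z} proved pointwise bounds without smallness. A small-data result related to \cite{N} is \cite{HLPZ}.

Several of our tools are borrowed. Correcting an approximate solution of high order from the singular time is a standard strategy for dispersive equations, see e.g.\ \cite{KST}. A velocity weight which becomes polynomial beyond a slowly growing radius also appears in \cite{J+}. We use a Povzner inequality as in \cite{BGP} and Carleman's integrals over planes \cite{C}. The uniqueness argument follows the $L^1$ method of Lions \cite{L}.

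\subsection{Structure of the paper}
Section~\ref{sec_prelim} collects properties of $Q$ and $G$, and Section~\ref{sec_bil} contains pointwise bilinear estimates. The approximate solution is built in Section~\ref{sec_app} and corrected in Section~\ref{sec_col}, which proves Theorem~\ref{thm_col}. Theorem~\ref{thm_non} is deduced in Section~\ref{sec_non}.

\section{Notation and preliminaries}\label{sec_prelim}
From now on $\alpha\in(0,1)$ is fixed, so that $\frac12<\beta<1$. We write $\jb v=(1+|v|^2)^{1/2}$ and $h_{\rm pos}=\max(h,0)$, $h_{\rm neg}=\max(-h,0)$. The symbol $\lesssim$ denotes an inequality up to a constant.

\subsection{The collision operator}
Fix $v\neq u$, put $z=v-u$, and draw $\omega$ from the probability measure $|\omega\cdot z|\d\omega/(\pi|z|)$ on $S_+^2$. Then $z-2(\omega\cdot z)\omega$ is uniformly distributed on the sphere of radius $|z|$. We will use the following facts.
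\begin{enumerate}[(Q1)]
\item $v^*$ and $u^*$ are uniformly distributed on the spheres of radius $\beta|z|/2$ around $v-\beta z/2$ and $u+\beta z/2$. By Archimedes' theorem, for fixed $y$ both $y\cdot v^*$ and $|v^*-y|^2$ are uniformly distributed on intervals, and likewise for $u^*$.
\item $|v^*|^2+|u^*|^2\le|v|^2+|u|^2$, $\int Q(f,g)\d v=0$ and
\[
\int|v|^2Q(f,f)\d v=-\frac{1-\alpha^2}8\iint|v-u|^3f(v)f(u)\d u\d v.
\]
\item $Q$ and $Q^+$ commute with translations and orthogonal maps. In particular, they obey Leibniz' rule. Moreover, $Q(f(\cdot/c),g(\cdot/c))=c^4Q(f,g)(\cdot/c)$.
\item If $\Phi$ is nondecreasing and subadditive and $w=e^{-\Phi(|\cdot|)}$, then $Q^+(wf,wg)\le wQ^+(f,g)$ for $f,g\ge0$. Indeed, $|v^*|,|u^*|\le|v|+|u|$.
\end{enumerate}
Let $\mathcal Rg(\omega,p)$ be the integral of $g$ over the plane $\{u\cdot\omega=p\}$. The Carleman representation reads $Q^+(f,g)=\frac12(\mathcal C(f,g)+\mathcal C(g,f))$, where
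\begin{align}\label{carleman}
\mathcal C(f,g)(\eta)=\frac1{\pi\beta^2}\int_{S^2}\int_0^\infty f(\eta-r\omega)\,\mathcal Rg\big(\omega,\eta\cdot\omega+(\beta^{-1}-1)r\big)\,r\d r\d\omega.
\end{align}
To see this, orient $\omega$ so that $r=\beta\,\omega\cdot(u-v)\ge0$. Then integrate in $u$ over the planes on which $r$ is constant, and substitute $\eta=v^*=v+r\omega$ for $v$.

\subsection{Function spaces and the cooling state}
For $\delta>0$ and $k\in\mathbb N_0$ let $Y^k_\delta$ be the Banach space of all $h\in C^k(\R^3)$ with
\[
\norm h_{k,\delta}:=\sum_{|\gamma|\le k}\sup_\eta e^{\delta|\eta|}|\partial^\gamma h(\eta)|<\infty.
\]
Let $\cY_b$ be the intersection of these spaces over all $k$ and all $\delta<b$. It is stable under differentiation and under multiplication by polynomials. Integrals of $Y_\delta^k$-valued functions are understood pointwise in $\eta$.

\begin{thm}[{\cite[Theorem 1.1]{MM06}, see also \cite[Section 1.2]{MM09}}]\label{thm_MM}
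There is a radial, strictly positive Schwartz function $G$ with
\[
Q(G,G)=3\nabla\cdot(\eta G),\qquad\int G\d\eta=1,\qquad G(\eta)\lesssim e^{-b_0|\eta|}\quad\text{for some }b_0>0.
\]
\end{thm}

The factor $3$ is arranged by a dilation. We may assume $b_0\le\frac16$. Interpolation on unit balls between the exponential bound and the bounds for high derivatives gives $G\in\cY_{b_0}$. By Jensen's inequality,
\begin{align}\label{jensen}
L(F)(\eta)\ge|\eta|\qquad\text{if $F\ge0$ is even and }\textstyle\int F=1.
\end{align}

\section{Bilinear estimates}\label{sec_bil}
For $0<\delta\le1$ and $20/\delta\le R\le\infty$ put
\[
w_R(\eta):=(1+|\eta|/R)^{-\delta R},\qquad w_\infty(\eta):=e^{-\delta|\eta|}.
\]
These weights decrease in $R$, so $w_R\le C_\delta\jb\eta^{-20}$.

\begin{lem}\label{lem_gain}
We have $Q^+(w_R,w_R)\le C_\delta(1+|\eta|/R)w_R$, with $C_\delta$ independent of $R$.
\end{lem}
\begin{proof}
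Write $w_R=e^{-\Phi(|\cdot|)}$, so that $\Phi$ is concave and increasing with $\Phi(0)=0$. Fix $u$ and $r=|v-u|$, and let the direction of $v-u$ be uniformly distributed. The laws of $v^*-u$ and $u^*-u$ are then rotation invariant. By (Q1), their squared lengths are uniformly distributed on $[(1-\beta)^2r^2,r^2]$ and $[0,\beta^2r^2]$. Both intervals have length at least $r^2/4$. Hence the densities of $v^*$ and $u^*$ at $\eta$ are at most $2/(\pi r^2d)$, where $d=|\eta-u|$, and they vanish for $d>r$.

By symmetry it suffices to treat pairs with $|u|\le|v|$. An outgoing velocity $\eta$ then satisfies $|\eta|\le|v|+|u|/2$ by (Q2). Thus $|v|\ge\varrho:=\max\{|u|,|\eta|-|u|/2\}$, and also $|v|\ge r-|u|$. This gives
\[
Q^+(w_R,w_R)(\eta)\lesssim\int_{\R^3}\frac{w_R(u)}d\int_d^\infty e^{-\Phi(\max\{\varrho,r-|u|\})}\,r\d r\d u.
\]
With $l=1+\varrho/R$ we have $\Phi(\varrho+y)=\Phi(\varrho)+\Phi(y/l)$. We split the inner integral at $r=\varrho+|u|\le d+2|u|$ and bound it by $C_\delta e^{-\Phi(\varrho)}(|u|+l)(d+|u|+l)$. Since $\varrho\ge|u|$, concavity yields
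\[
\Phi(|\eta|)\le\Phi(\varrho)+\tfrac12|u|\Phi'(|u|)\le\Phi(\varrho)+\tfrac12\Phi(|u|).
\]
Finally, $l\lesssim\jb u\,l_\eta$ with $l_\eta=1+|\eta|/R\lesssim\jb\eta$. Therefore
\[
Q^+(w_R,w_R)(\eta)\le C_\delta\,l_\eta w_R(\eta)\int\jb u^{-8}\Big(1+\frac{l_\eta}{|\eta-u|}\Big)\d u\le C_\delta\,l_\eta w_R(\eta).\qedhere
\]
\end{proof}

The loss term is unbounded, but only through the mass. We therefore set
\[
N(F,H):=Q(F,H)+\tfrac12\jb\eta\Big(F\int H+H\int F\Big).
\]

\begin{lem}\label{lem_N}
For $0<\delta\le1$ and $k\in\mathbb N_0$,
\begin{align}
\norm{Q^+(F,H)}_{k,\delta}+\norm{N(F,H)}_{k,\delta}&\le C_{k,\delta}\sum_{i+j=k}\norm F_{i,\delta}\norm H_{j,\delta},\label{tame}\\
|\nabla Q^+(F,H)(\eta)|&\le C_\delta\jb\eta\norm F_{1,\delta}\norm H_{0,\delta}.\label{lip}
\end{align}
\end{lem}
\begin{proof}
The function $L(F)-\jb\eta\int F$ and its derivatives up to order $j$ are bounded by $C\norm F_{j,\delta}$. So \eqref{tame} follows from Lemma~\ref{lem_gain} with $R=\infty$ and Leibniz' rule.

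For \eqref{lip} we use \eqref{carleman}. In $\mathcal C(F,H)$ we substitute $p=\eta\cdot\omega+(\beta^{-1}-1)r$ for $r$. Then $\eta$ occurs only in the factor $\max(r,0)F(\eta-r\omega)$, whose $\eta$-gradient is $O(\jb\eta\norm F_{1,\delta})$, and $\int|\mathcal RH|\d p\le\norm H_{L^1}$. In $\mathcal C(H,F)$ we substitute $y=\eta-r\omega$. Then $H(y)$ is integrated against a kernel whose $\eta$-gradient is $O(\jb\eta(1+|\eta-y|^{-2})\norm F_{1,\delta})$.
\end{proof}

\section{An approximate solution}\label{sec_app}
\subsection{Linearization at the cooling state}
Let $\cL h:=2Q(G,h)-3\nabla\cdot(\eta h)$. The next lemma is all we need to know about this operator.

\begin{lem}\label{lem_res}
Let $0<b\le b_0$ and $z_0\in\R$. For every polynomial $S(\sigma)$ with coefficients in $\cY_b$ there is a polynomial $H(\sigma)$ with coefficients in $\cY_b$ such that
\[
(\partial_\sigma-\cL)(e^{z_0\sigma}H)=e^{z_0\sigma}S.
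\]
The map $S\mapsto H$ is linear, continuous in the coefficients, and commutes with orthogonal maps.
\end{lem}
\begin{proof}
Write $\cL=K-\mathcal M$ with
\[
\mathcal Mh=3\eta\cdot\nabla h+(9+L(G))h,\qquad Kh=2Q^+(G,h)-GL(h).
\]
Fix $k\ge1$ and $\delta<b$. Let $Y=Y_\delta^k$, and let $X$ be the Banach space of all $h$ with $\jb\eta h\in Y$ and $\eta\cdot\nabla h\in Y$. Integration of $(z+\mathcal M)h=S$ along rays leads to
\begin{align}\label{ray}
h(\eta)=\int_0^\infty\exp\Big(-(z+9)\sigma-\int_0^\sigma L(G)(e^{-3\sigma'}\eta)\d\sigma'\Big)S(e^{-3\sigma}\eta)\d\sigma.
\end{align}
Suppose that the derivatives of $S\in Y$ of order less than $k$ vanish at $0$. The $\eta$-derivatives of the exponent are bounded. By \eqref{jensen}, the integrand and its $\eta$-derivatives up to order $k$ are therefore at most
\[
C\norm S_{k,\delta}\,e^{-\delta|\eta|}\,e^{-\sigma\operatorname{Re}z}\,e^{-(\frac13-\delta)(1-e^{-3\sigma})|\eta|}\min\{1,e^{-3\sigma}\jb\eta\}^k.
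\]
For $\operatorname{Re}z>-3k$ the integral of this is $O(\jb\eta^{-1}e^{-\delta|\eta|})$. Hence $z+\mathcal M$ is an isomorphism between the subspaces of $X$ and $Y$ defined by the vanishing condition. These have finite codimension, so $z+\mathcal M:X\to Y$ is Fredholm. For $z>0$, formula \eqref{ray} inverts $z+\mathcal M$ on all of $Y$, and the inverse has norm $O(1/z)$ on $Y$. As $K$ is bounded on $Y$, the operator $z-\cL:X\to Y$ is invertible for large $z$.

Next, $K:X\to Y$ is compact. On the unit ball of $X$, the derivatives of $Kh$ up to order $k$ are locally equicontinuous by Leibniz' rule and \eqref{lip}. They are also uniformly $o(e^{-\delta|\eta|})$ at infinity. This follows from Lemma~\ref{lem_gain} and
\[
\jb\eta^{-1}e^{-\delta|\eta|}\le\epsilon e^{-\delta|\eta|}+C_\epsilon e^{-\delta'|\eta|},\qquad\delta<\delta'<b_0,\quad\epsilon>0.
\]
Thus $z-\cL$ is a holomorphic family of Fredholm operators on $\{\operatorname{Re}z>-3k\}$ which is invertible at one point. By the analytic Fredholm theorem its inverse is meromorphic. For $S_0\in\cY_b$ the functions $(z-\cL)^{-1}S_0$ obtained from different $(k,\delta)$ agree for large $z$, and hence wherever both are defined. For $S=\sigma^jS_0$ we can therefore take
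\[
e^{z_0\sigma}H=\operatorname*{Res}_{z=z_0}\frac{j!\,e^{z\sigma}}{(z-z_0)^{j+1}}(z-\cL)^{-1}S_0.\qedhere
\]
\end{proof}

\subsection{The transition layer}
For $\sigma\in\R$ and $n\in S^2$ put
\[
\theta=e^\sigma,\qquad q=\frac1{1+\theta},\qquad B=(2+q)I-(1-q)\,n\otimes n,\qquad\cP H:=\partial_\sigma H+\nabla_\eta\cdot(B\eta\,H).
\]
Then $I\le B\le3I$, and $B=3I$ at $\theta=0$. At the edge of the collapsing ball the gas will be described by
\begin{align}\label{layer}
\cP\Gamma=Q(\Gamma,\Gamma),\qquad\Gamma\to G\quad(\sigma\to-\infty).
\end{align}
Let $\cA_b$ be the class of smooth functions $H(\sigma,n,\eta)$ with the following two properties.
\begin{enumerate}[(a)]
\item There are polynomials $H_j(\sigma)$, $j\ge1$, with coefficients in $C^\infty(S^2,\cY_b)$ such that, for every $J$, $H-\sum_{j\le J}e^{j\sigma}H_j=O(e^{J\sigma})$ as $\sigma\to-\infty$.
\item $H$ grows at most exponentially as $\sigma\to+\infty$.
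\end{enumerate}
Both are required in every norm of $\cY_b$ and after applying any derivative in $(\sigma,n)$. The rate in (b) may depend on the norm and on the derivative. The class $\cA_b$ is stable under $Q$, under differentiation, and under multiplication by $\theta$, by $q$ and by polynomials in $(n,\eta)$. It contains $\theta\cY_b$.

\begin{prop}\label{prop_layer}
There are $b\in(0,b_0)$ and a solution $\Gamma\in G+\cA_b$ of \eqref{layer} with
\begin{align}\label{Gbounds}
\int\Gamma\d\eta=1,\qquad0\le\Gamma\le Ce^{-b|\eta|},\qquad\inf_{|\eta|\le\varrho}\Gamma\ge C_\varrho^{-1}(1+\theta)^{-C_\varrho}\quad\text{for every }\varrho>0.
\end{align}
Moreover, for every $z\in\R$ and $S\in\cA_b$ there is $H\in\cA_b$ with
\begin{align}\label{linlayer}
(\cP-z)H-2Q(\Gamma,H)=S.
\end{align}
\end{prop}
\begin{proof}
For functions of mass one, the equation in \eqref{layer} is equivalent to
\begin{align}\label{layer2}
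(\cP+\jb\eta)\Gamma=N(\Gamma,\Gamma).
\end{align}
Along the characteristics $\eta'=B\eta$ we have $|\eta|\le|\eta|'\le3|\eta|$. The explicit formula for the forward propagator of $\cP+\jb\eta$ thus shows that it is uniformly bounded on each $Y^k_\delta$ with $\delta\le\frac13$. By \eqref{tame}, equation \eqref{layer2} is locally well posed in these spaces, and a solution stays in $Y_\delta^k$ as long as it stays bounded in $Y^0_\delta$.

\emph{Step 1: Construction near $\sigma=-\infty$.} We expand $B$ in powers of $\theta$. Lemma~\ref{lem_res} gives, recursively in $j$, polynomials $\Gamma_j$ such that $\Gamma^J=G+\sum_{j\le J}e^{j\sigma}\Gamma_j$ solves \eqref{layer} with an error $o(e^{J\sigma})$ in $\cY_{b_0}$. Integration in $\eta$ shows that $\int\Gamma^J=1+o(e^{J\sigma})$, so $\Gamma^J$ solves \eqref{layer2} with the same accuracy.

Let $\delta_1=b_0/2$. We solve Duhamel's equation for $h=\Gamma-\Gamma^J$ from $-\infty$ in the norm $\sup_{\sigma\le\sigma_0}e^{-J\sigma}\norm h_{k,\delta_1}$. The time integral gains a factor $1/J$. So we have a contraction if $J$ is large in terms of $k$ and $\sigma_0$ is then sufficiently negative. By the uniqueness part of this argument for $k=0$, the solution $\Gamma$ does not depend on $J$ and $k$. It is even in $\eta$ and invariant under simultaneous rotations of $(n,\eta)$. The function $y=\int\Gamma-1$ satisfies $y'=y\int\jb\eta\Gamma$ and $y=O(e^{J\sigma})$ for all $J$. Hence $y=0$.

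\emph{Step 2: Nonnegativity.} Since $Q^+(\Gamma,\Gamma)\ge-2Q^+(\Gamma_{\rm pos},\Gamma_{\rm neg})$ and $L(\Gamma)-\jb\eta$ is bounded, Lemma~\ref{lem_gain} gives for $\delta\le\delta_1$
\begin{align}\label{negpart}
(\cP+\jb\eta)\Gamma_{\rm neg}\le C_\delta\norm\Gamma_{0,\delta}\norm{\Gamma_{\rm neg}}_{0,\delta}\,e^{-\delta|\eta|}.
\end{align}
Given $\varrho$, we can decrease $\sigma_0$ so that $\Gamma>0$ for $\sigma\le\sigma_0$ and $|\eta|\le\varrho$, because $G>0$. Let $P=\sup_{\sigma\le\sigma_0}\norm{\Gamma_{\rm neg}}_{0,\delta_1}$. Along each characteristic, $y=e^{\delta_1|\eta|}\Gamma_{\rm neg}$ vanishes near $-\infty$ and satisfies $y'+\frac\varrho2y\le CP$. Hence $P\le2CP/\varrho$, and $P=0$ if $\varrho$ is large. By \eqref{negpart} and Gronwall's lemma, every continuation of $\Gamma$ is nonnegative.

\emph{Step 3: Uniform bounds.} Let $b\le\delta_1/2$, and continue $\Gamma$ beyond $\sigma_0$ as a maximal solution in $Y^0_b$. The constants in this step do not depend on $b$. By (Q2) and Jensen's inequality, $y=\int|\eta|^2\Gamma$ satisfies $y'\le6y-\frac{1-\alpha^2}8y^{3/2}$. Thus $\int(1+|\eta|)\Gamma\le C_0$.

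Let $F=e^{b\min\{|\eta|,\varrho_1\}}\Gamma$, with $\varrho_1$ arbitrary, and $M_j=\int|\eta|^jF$. By (Q4) and \eqref{jensen},
\begin{align}\label{sub}
\cP F+\tfrac12|\eta|F\le Q^+(F,F).
\end{align}
Put $\mathsf E=|v|^2+|u|^2$. By (Q1) and (Q2), $|v^*|^2$ is uniformly distributed on a subinterval of $[0,\mathsf E]$ with midpoint
\[
\tfrac14|v+u+(1-\beta)(v-u)|^2+\tfrac14\beta^2|v-u|^2\le\tfrac34\mathsf E.
\]
This interval either lies in $[0,\frac78\mathsf E]$ or has length at least $\frac14\mathsf E$. The same holds for $u^*$. So the mean of $|v^*|^p+|u^*|^p$ is at most $\epsilon_p\mathsf E^{p/2}$, where $\epsilon_p\to0$ as $p\to\infty$. For even $p$ we expand $(|v|+|u|)\mathsf E^{p/2}$ and obtain from \eqref{sub}
\[
M_p'\le(3p+C_pM_1)M_p-(\tfrac12-\epsilon_pM_0)M_{p+1}.
\]
Fix $p\ge2$ with $2C_0\epsilon_p\le\frac14$, and recall that $M_{p+1}\ge M_p^{1+1/p}M_0^{-1/p}$. It follows that $M_p\le C_1$ at $\sigma_0$ and as long as $M_0+M_1\le2C_0$. On the other hand,
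\[
M_0+M_1\le e^{b\varrho}C_0+2M_p/\varrho\qquad\text{for all }\varrho\ge1.
\]
We choose first $\varrho$ large and then $b$ small, so that $e^{b\varrho}C_0+2C_1/\varrho<2C_0$. By continuity, $M_0+M_1\le2C_0$ on the whole interval of existence.

By (Q1), each component of an outgoing velocity is uniformly distributed on an interval of length $\beta|v-u|$. Hence $\mathcal RQ^+(F,F)\le M_0^2/\beta$. The propagator of $\cP$ from $\sigma'$ to $\sigma$ is the push-forward by a symmetric matrix with eigenvalues at least $e^{\sigma-\sigma'}$. It multiplies both $\sup\mathcal RF$ and $\sup F$ by at most $e^{\sigma'-\sigma}$. So \eqref{sub} gives $\mathcal RF\le C$. Now \eqref{carleman} yields
\[
Q^+(F,F)(\eta)\lesssim\int\frac{F(y)}{|\eta-y|}\d y\lesssim(\sup F)^{1/3}M_0^{2/3},
\]
and \eqref{sub} gives $F\le C$, uniformly in $\varrho_1$. Therefore $\Gamma$ is global and $\Gamma\le Ce^{-b|\eta|}$.

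\emph{Step 4: Derivatives and lower bound.} By \eqref{tame}, Gronwall's lemma and induction on $k$, each norm $\norm\Gamma_{k,b}$ grows at most exponentially. Rotation invariance converts $n$-derivatives into $\eta$-derivatives, and $\sigma$-derivatives are given by the equation. The same applies to $\Gamma-\Gamma^J$, so $\Gamma-G\in\cA_b$. The lower bound in \eqref{Gbounds} holds near $\sigma=-\infty$. It extends to all $\sigma$, because backward characteristics stay in $\{|\eta|\le\varrho\}$ and $\Gamma'\ge-(\varrho+C)\Gamma$ along them.

\emph{Step 5: The linear equation.} Equation \eqref{linlayer} can be written as
\[
(\cP+\jb\eta)H=zH+2N(\Gamma,H)-\jb\eta\Gamma\textstyle\int H+S.
\]
Lemma~\ref{lem_res} provides a formal solution $\sum_{j\ge1}e^{j\sigma}H_j$. In each $Y^k_\delta$ with $\delta<b$ we truncate it at a high order and solve for the remainder from $-\infty$, as in Step 1. The result does not depend on these choices. Since $\norm\Gamma_{0,b}$ is bounded, \eqref{tame} and Gronwall's lemma give at most exponential growth, by induction on $k$. The generators of simultaneous rotations of $(n,\eta)$ commute with the equation, which controls the $n$-derivatives. The $\sigma$-derivatives again follow from the equation.
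\end{proof}

\subsection{Expansion to all orders}
Let $\tau=T-t\in(0,\frac12]$. For $a\in\R^3$ write $r=|a|$ and $n=a/r$. Let $\psi(r)=0$ for $r\le1$ and $\psi(r)=e^{-1/(r-1)}$ for $r>1$, and put
\[
\lambda=\tau+\psi(r),\qquad\mu=\lambda+r\psi'(r),\qquad\theta=e^\sigma=\frac{r\psi'(r)}\lambda,\qquad\ell=-\log\lambda.
\]
The point $x=\lambda a$ moves with constant velocity $-a$. The map $a\mapsto x$ is a diffeomorphism of $\R^3$ whose differential has the eigenvalues $\lambda,\lambda,\mu$. In the limit $\tau\to0$ it sends the unit ball to the origin. We change variables by
\begin{align}\label{change}
x=\lambda a,\qquad v=-a+c\,\eta,\qquad f=A\,F(t,a,\eta),\qquad\text{where }c=\lambda\mu,\quad A=\lambda^{-1}c^{-4}.
\end{align}
Then $A\d x\d v=\d a\d\eta$. With $D=\partial_t+v\cdot\nabla_x$ one computes
\begin{align}\label{flow}
\lambda Da=\lambda^2\big((1+\theta)\eta-\theta(n\cdot\eta)n\big),\qquad\lambda D\eta=B\eta-(\lambda Da\cdot\nabla_a\log c)\,\eta.
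\end{align}
At fixed $a$ we have $\lambda\partial_t\log A=\operatorname{tr}B$ and, for $r>1$, $\lambda\partial_t\sigma=1$. By (Q3), the Boltzmann equation becomes $\cD F=Q(F,F)$, where
\begin{align*}
\cD F&:=\lambda A^{-1}D(AF)=\lambda\partial_tF+\nabla_\eta\cdot(B\eta F)+\mathcal TF,\\
\mathcal TF&:=\lambda Da\cdot\big(\nabla_aF-(\eta\cdot\nabla_\eta F)\nabla_a\log c+F\nabla_a\log A\big).
\end{align*}
We regard $\Gamma$ as a function of $(\tau,a,\eta)$, with $\Gamma=G$ for $r\le1$. There $A\Gamma$ is the solution \eqref{exact}.

\begin{prop}\label{prop_app}
On $\{0<\tau\le\frac12,\ r\le2\}$ the function $\Gamma$ is smooth, and there is a smooth function $F'$, vanishing for $r\le1$, with the following property. Let
\[
E_0:=Q(\Gamma+F',\Gamma+F')-\cD(\Gamma+F').
\]
Then, for all $k$ and $J$ and in every norm of $\cY_b$,
\[
\nabla_a^k\Gamma=O(\lambda^{-1/2}),\qquad\nabla_a^kF'=O(\lambda^{3/2}),\qquad\nabla_a^kE_0=O(\lambda^J).
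\]
\end{prop}
\begin{proof}
Let $1<r\le2$ and $\varrho=1/(r-1)$. Then $\varrho\ge\ell>0$ and $\theta=r\varrho^2e^{\ell-\varrho}$. Hence, for every $j$,
\begin{align}\label{polylog}
\varrho^j\theta^{1/2}(1+\theta)^j\le C_j\varrho^{3j+1}e^{(\ell-\varrho)/2}\le C_j'(1+\ell)^{3j+1}.
\end{align}
Let $\cB$ consist of the finite sums of terms $p(r)H(\sigma,n,\eta)$, where $H\in\cA_b$ and $p$ is a polynomial in $r$, $r^{-1}$ and $\varrho$. The function $(\log r\psi')'$ is such a polynomial, and
\begin{align}\label{grads}
\nabla_a\log\lambda=\frac\theta rn,\qquad\nabla_a\sigma=\Big((\log r\psi')'-\frac\theta r\Big)n,\qquad\nabla_a\log\mu=\frac\theta rn+\theta q\nabla_a\sigma.
\end{align}
Therefore each class $\lambda^j\cB$ is stable under $\lambda\partial_t$ and $\nabla_a$, and $\mathcal T$ maps it into $\lambda^{j+2}\cB$. Since $\nabla_a\log c$ and $\nabla_a\log A$ contain the factor $\theta$, also $\mathcal T\Gamma\in\lambda^2\cB$. By \eqref{polylog}, an element of $\cB$ is bounded by a power of $1+\ell$ in every norm of $\cY_b$, and it tends to $0$ as $r\to1$, locally uniformly in $\tau>0$. Its extension by zero to $r\le1$ is thus smooth.

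We apply \eqref{linlayer} with $z=2j$ and find recursively $F_j\in\lambda^{2j}\cB$, $j\ge1$, with
\[
\lambda\partial_tF_j+\nabla_\eta\cdot(B\eta F_j)-2Q(\Gamma,F_j)=-\mathcal TF_{j-1}+\sum_{0<i<j}Q(F_i,F_{j-i}),\qquad F_0:=\Gamma.
\]
The error of $\sum_{j\le J}F_j$ is then $O(\lambda^{2J+1})$, together with its derivatives.

Fix a smooth $\chi_0:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. As in Borel's lemma, put $F'=\sum_{j\ge1}\chi_0(\lambda/\lambda_j)F_j$. By \eqref{polylog} and \eqref{grads}, the derivatives of the cutoffs with respect to $\lambda\partial_t$ and $\nabla_a$ are bounded by powers of $1+\ell$, uniformly in $\lambda_j$. So we can choose $\lambda_j\downarrow0$ such that the $j$-th term and its derivatives up to order $j$ have norm at most $2^{-j}\lambda^{2j-1/2}$ in $Y^j_{bj/(j+1)}$. Then $F'-\sum_{1\le j\le J}F_j=O(\lambda^{2J+3/2})$ with all derivatives, for every $J\ge0$. The claim follows.
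\end{proof}

\section{Collapse from smooth initial data}\label{sec_col}
\subsection{Parameters and weights}
Let $\delta=\min\{b/4,1/100\}$. In this section constants depend only on $\alpha$, unless stated otherwise. We choose, in this order, a large number $R_0$, a function $R$, a small number $\kappa$, a small time $T\le\kappa/2$ and a large number $R_1$. Constants $C_\kappa$ may depend on $R_0$, $R$, $\kappa$ and $g$, but not on $T$.

The function $R=R(\ell)$ is smooth, equals $R_0$ for $\ell\le0$ and tends to infinity. Its derivatives are bounded and $0\le R'\le1$. With $\Omega(\ell):=\exp(-\int_0^\ell R)$ we require for $r\le2$ that
\begin{align}
\Gamma&\ge\lambda&&\text{if $|\eta|\le2R$ and $\ell$ is large},\label{R1}\\
\norm{\nabla_a^jE_0}_{k,3\delta}&\le C_{j,k,R}\,\lambda^2\Omega(\ell)&&\text{for all }j,k.\label{R2}
\end{align}
Both hold if $R$ grows slowly enough. This follows by a diagonal argument from \eqref{Gbounds}, \eqref{polylog}, Proposition~\ref{prop_app} and $\Omega(\ell)\ge\lambda^{R(\ell)}$.

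Let $r_j=1+j\kappa$. On $\{r\le r_4\}$ the quantity $\lambda$ is as small as we like. Since $R\le R_0+\ell$, we may assume there that \eqref{R1} applies and that
\[
\lambda R^2\le1,\qquad2\mu R\le1,\qquad c\le\delta,\qquad|x|<1.
\]
Slow and fast particles will be distinguished by the sign of
\[
\phi:=|\eta|-R-\delta\,\frac{\eta\cdot B\eta}{|\eta|},\qquad\text{which satisfies}\quad0.97|\eta|-R\le\phi\le|\eta|-R.
\]
For $r\le r_4$ we thus have
\begin{align}\label{small}
\lambda R|\eta|+\lambda^{1/2}(R+|\eta|)\lesssim1+|\phi|/R.
\end{align}
If also $\phi\le2$, then $|\eta|\le2R$, $|Da|\le\mu|\eta|\le1$ and $\jb v\le4$. We define
\[
\chi:=\chi_0\Big(\frac{r-1}\kappa-2\Big),\qquad\zeta_-:=\chi_0(\phi+1)\,\chi_0\Big(\frac{r-1}\kappa\Big),\qquad\zeta_+:=1-\zeta_-,\qquad\nu:=\chi\jb\eta.
\]
So $\chi=1$ for $r\le r_3$ and $\chi=0$ for $r\ge r_4$. The smooth functions $\zeta_\pm$ are supported in
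\[
\cU_-:=\{\phi\le1\text{ and }r\le r_2+\tau\},\qquad\cU_+:=\{\phi\ge0\text{ or }r\ge r_1-t\}.
\]
Let $\lambda^0=T+\psi(r)$ and $\ell^0=-\log\lambda^0$. Our weights are
\begin{gather*}
w:=\max\{w_\infty,e^{-4\delta R}w_{R_0}\},\qquad V:=w\,e^{-\tau\jb v/T},\qquad\Xi:=\lambda^0\,\frac{\Omega(\ell)}{\Omega(\ell^0)},\\
W_k:=\Xi\,e^{-|x|}\,V\exp\Big(\int_0^\ell\min\{4k,R^{1/4}\}\Big),\qquad m:=\mathbf 1_{\{r\le r_3\}}\big(\sqrt R+|\phi|\big)+\frac{\lambda\jb v}T.
\end{gather*}
Since $R\to\infty$, the weight $W_k$ is comparable to $\lambda^{-4k}W_0$, with constants depending on $k$ and $R$. We have $\Xi\le\lambda$, with equality at $t=0$. For $r\le r_4$ we have $\jb v\le3+\delta|\eta|$, and so
\begin{align}\label{lowerW}
\Xi\ge\lambda\Omega(\ell),\qquad e^{-|x|}V\gtrsim e^{-2\delta|\eta|}\qquad(r\le r_4).
\end{align}
Finally, $w=w_\infty$ for $|\eta|\le4R$ and $w=e^{-4\delta R}w_{R_0}$ for $|\eta|\ge6R$. Hence
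\begin{align}\label{gradw}
|\nabla_\eta\log w|\le\delta\min\{1,6R/|\eta|\}.
\end{align}

\subsection{A forward--backward transport estimate}
Along a line $t\mapsto(x+tv,v)$ the equation $(\cD+\nu)h=S$ reads
\[
\frac{\mathrm d}{\mathrm dt}(\mathcal Ih)=\frac{\mathcal IS}\lambda,\qquad\mathcal I:=A\exp\int_0^t\frac\nu\lambda\d t'.
\]
The \emph{forward solution} is obtained by integrating from $0$ with given data. The \emph{backward solution} is $h=-\mathcal I^{-1}\int_t^T\mathcal IS\lambda^{-1}\d t'$.

\begin{lem}\label{lem_transport}
Let $S_\pm$ vanish outside $\cU_\pm$ and let $h^0$ vanish outside $\cU_+\cap\{t=0\}$. Assume $|S_\pm|\le mW_k$ and $|h^0|\le W_k|_{t=0}$. Let $h_+$ be the forward solution with source $S_+$ and data $h^0$, and $h_-$ the backward solution with source $S_-$. Then $h_\pm$ vanishes outside $\cU_\pm$ and $|h_\pm|\lesssim W_k$, uniformly in $k$.
\end{lem}
\begin{proof}
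Let first $r\le r_3$. By \eqref{polylog} and \eqref{grads}, the $a$-gradients of $\ell$, $\ell^0$, $\log\mu$ and $B$ are bounded by powers of $1+\ell$. So \eqref{flow} gives
\begin{gather*}
\lambda D\ell=1+O(\lambda|\eta|),\qquad\lambda D\ell^0=O(\lambda|\eta|),\qquad\lambda D\eta=B\eta+O(\lambda|\eta|^2),\\
|\lambda DB|\le1+O(\lambda|\eta|),\qquad\lambda D\log A=O(1+\lambda|\eta|).
\end{gather*}
If $|\phi|\le R/2$, then $R/2\le|\eta|\le2R$, and for large $R_0$ we obtain the transversality bound
\begin{align}\label{transv}
\lambda D\phi\ge(1-28\delta)|\eta|-C\ge R/4.
\end{align}
Recall that $|Da|\le1$ where $\phi\le2$. It follows that a line which lies in $\cU_-$ at some time lies in $\cU_-$ at all earlier times. The same holds for the complement of $\cU_+$. This proves the statement on the supports.

Put $\Lambda=\lambda D\log(\mathcal IW_k)=\nu+\lambda D\log(AW_k)$. For $r\le r_3$ we have $\nu=|\eta|+O(1)$ and, by \eqref{gradw},
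\[
\lambda D\log\Xi=-R+O(\lambda R|\eta|),\qquad\lambda D\log w\ge-\delta\frac{\eta\cdot B\eta}{|\eta|}-C(1+\lambda R|\eta|).
\]
For $|\eta|<4R$ the last bound is an equality up to an error of the same size. The factor $e^{-|x|-\tau\jb v/T}$ contributes $\lambda\jb v/T+O(\lambda|v|)$, and the last factor of $W_k$ contributes $O(R^{1/4}+\lambda R|\eta|)$. With \eqref{small} we find
\[
\Lambda\ge\phi+\frac{\lambda\jb v}{2T}-C\Big(R^{1/4}+\frac{|\phi|}R\Big)\quad\text{for }r\le r_3,\qquad\Lambda\le\phi+\frac{8\lambda}T+CR^{1/4}\quad\text{on }\cU_-.
\]
Near $\phi=0$ these bounds have no useful sign, and we use \eqref{transv}. Let $\Theta$ be smooth and nondecreasing, with $\Theta'=1$ on $[-1,1]$ and $\Theta'=0$ outside $[-2,2]$. The functions
\[
y_+=e^{\Theta(\phi/\sqrt R)},\qquad y_-=e^{10\tau/T}/y_+
\]
are comparable to $1$. For $r\le r_3$, \eqref{transv} gives $\lambda D\log y_+\ge\frac18\sqrt R\,\mathbf 1_{\{|\phi|\le\sqrt R\}}$. For large $R_0$ we conclude that
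\begin{align}\label{barrier}
\pm(\Lambda+\lambda D\log y_\pm)\gtrsim m,
\end{align}
with the lower sign on $\cU_-$ and with the upper sign on $\{\phi\ge0,\ r\le r_3\}$.

The rest of $\cU_+$ lies in $\{r\ge1+\kappa/2\}$. There $\lambda^{-1}$ and $R$ are at most $C_\kappa$, $|Da|\le C_\kappa(|v|+r)$, and the $a$-gradients of $\lambda$, $\mu$ and $B$ are at most $C_\kappa r^{-2}$. By \eqref{gradw}, both $\Lambda+\lambda D\log y_+$ and $m$ differ from $\lambda\jb v/T$ by at most $C_\kappa\jb v$. So \eqref{barrier} holds on all of $\cU_+$ if $T$ is small.

By \eqref{barrier}, along every line and within $\cU_\pm$,
\[
\frac{\mathcal I|S_\pm|}\lambda\le\frac{m\,\mathcal IW_k}\lambda\lesssim\pm\frac{\mathrm d}{\mathrm dt}(\mathcal IW_ky_\pm).
\]
For $h_+$ we integrate from the time at which the line enters $\cU_+$, or from $0$. For $h_-$ we integrate up to the time at which it leaves $\cU_-$, or up to $T$. This gives $|h_\pm|\lesssim W_k$.
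\end{proof}

\subsection{The fixed point}
We look for a solution $F=\bar F+h$, where $\bar F:=\chi(\Gamma+F')+g/A$. Note that $g$ vanishes for $r\le r_4$. The equation for $h$ is
\begin{align}\label{heq}
(\cD+\nu)h=\mathcal N(h):=E+\mathcal Kh+Q(h,h),
\end{align}
with $E:=Q(\bar F,\bar F)-\cD\bar F$ and $\mathcal Kh:=2Q(\bar F,h)+\nu h$.

\begin{lem}\label{lem_source}
If $|h|\le W_k$ and $|\tilde h|\le W_0$, then $|\mathcal Kh|+|Q(h,\tilde h)|\lesssim R_0^{-1/2}mW_k$, uniformly in $k$.
\end{lem}
\begin{proof}
Since $w_\infty\le w_{R_0}$, Lemma~\ref{lem_gain} gives
\[
Q^+(w,w)\lesssim w_\infty+e^{-4\delta R}(1+|\eta|/R_0)w_{R_0}.
\]
For $|\eta|\le3R$ the last term is $O(w_\infty)$, and for $|\eta|\ge3R$ we have $|\eta|\le2\phi$. Applying (Q4) in the variable $v$, we get
\begin{align}\label{QV}
Q^+(V,V)\lesssim(1+|\phi|/R_0)V,\qquad L(V)\lesssim\jb\eta.
\end{align}
The quotient $W_k/V$ does not depend on the velocity.

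For $r\le r_3$ we have $|\bar F|\lesssim e^{-3\delta|\eta|}$ and $\int\bar F=1+O(\lambda)$. Hence $\jb\eta|\bar F|\lesssim V$ by \eqref{lowerW}, and $|\nu-L(\bar F)|\lesssim1+\lambda|\eta|$. By \eqref{QV} and $\Xi\le\lambda$,
\begin{gather*}
|\mathcal Kh|=\big|2Q^+(\bar F,h)-\bar FL(h)+(\nu-L(\bar F))h\big|\lesssim(1+|\phi|/R_0+\lambda|\eta|)W_k,\\
|Q(h,\tilde h)|\lesssim\lambda e^{-|x|}(R+|\eta|)W_k.
\end{gather*}
The claim follows from \eqref{small} and $1+|\phi|/R_0\le R_0^{-1/2}m$.

For $r>r_3$ we use that $\bar F$ has bounded support in $x$, that $\jb\eta|\bar F|\le C_\kappa V$, and that $e^{-|x|}(R+|\eta|)\le C_\kappa\jb v$. Both terms are then at most $C_\kappa\jb vW_k\le C_\kappa TmW_k$, which suffices for small $T$.
\end{proof}

We also need a moment estimate. If $p,\tilde p\ge0$ are functions of $v$, then
\begin{align}\label{cubic}
\int\jb v^3Q(\tilde p,p)\d v\lesssim\int\jb u^4\tilde p\d u\int\jb v^2p\d v.
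\end{align}
This holds because $\jb{v^*}^3+\jb{u^*}^3\le(\jb v^2+\jb u^2)^{3/2}\le\jb v^3+C\jb v\jb u^3$.

\begin{proof}[Proof of Theorem~\ref{thm_col}]
\emph{Existence.} We use the data of the forward part to remove the velocity tails. Let
\[
h^0:=-\chi\Big[\big(1-\chi_0(|\eta|/R_1)\big)\Gamma+\big(1-\chi_0(\phi)\big)F'\Big]_{t=0},\qquad R_1\ge2R(-\log T).
\]
This function vanishes where $\phi\le1$, and by \eqref{lowerW}
\[
|h^0|\lesssim\big(\lambda^{1/2}+T^{-1}e^{-\delta R_1}\big)W_0|_{t=0}.
\]
For $r\le r_3$ we have $E=E_0$, so $|E|\le C_R\lambda W_0$ by \eqref{R2} and \eqref{lowerW}. For $r>r_3$ we have $|E|\le C_\kappa W_0\le C_\kappa TmW_0$. By the choice of $\kappa$, $T$ and $R_1$, the quantities $\sup|h^0|/W_0$ and $\sup|E|/(mW_0)$ are therefore as small as we like.

Given $h$, let $h_+$ be the forward solution with source $\zeta_+\mathcal N(h)$ and data $h^0$, and let $h_-$ be the backward solution with source $\zeta_-\mathcal N(h)$. For large $R_0$, Lemmas~\ref{lem_transport} and~\ref{lem_source} show that $\Psi(h):=h_++h_-$ is a contraction of $\{|h|\le W_0/4\}$ in the norm $\sup|h|/W_0$, and that $|h_+|+|h_-|\le W_0/4$. Its fixed point solves \eqref{heq}. Thus $f=A(\bar F+h)$ solves the Boltzmann equation on $[0,T)$.

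\emph{Smoothness.} Here constants $C_k$ may depend on all parameters. Let $Z$ run through the vector fields $\partial_{x_i}$ and $\partial_{v_i}-\tau\partial_{x_i}$, and put $\cZ=A^{-1}ZA$. The fields $Z$ commute with $D$. Hence $\cZ$ commutes with $\lambda^{-1}\cD$, and by (Q3) it obeys Leibniz' rule on $\lambda^{-1}Q$. Let
\[
[h]_k:=\max_{|\gamma|=k}\sup|\cZ^\gamma h|/W_k.
\]
We prove by induction on $k$ that $[h_+]_k+[h_-]_k$ is bounded along the iteration of $\Psi$ starting at $0$. For $|\gamma|=k\ge1$,
\[
(\cD+\nu)\cZ^\gamma h_\pm=\zeta_\pm\big(\mathcal K\cZ^\gamma h+2Q(h,\cZ^\gamma h)\big)+\lambda\cZ^\gamma(\zeta_\pm E/\lambda)+S_\pm^\gamma.
\]
The remainder $S_\pm^\gamma$ vanishes outside $\cU_\pm$ and contains $h$ and $h_\pm$ only with fewer than $k$ derivatives. Each of its terms is either quadratic in $h$, or has $i\ge1$ derivatives on $\zeta_\pm$, $\nu/\lambda$ and $\bar F$.

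Let $r\le r_3$. In the variables \eqref{change}, each $Z$ is a combination of $\partial_{a_j}$, $\partial_{\eta_j}$ and $\eta\cdot\nabla_\eta$ with coefficients of size $\lambda^{-1}$, $\lambda^{-3}$ and $\lambda^{-2}$, and $Z\log A=O(\lambda^{-2})$. Each $a$-derivative of these coefficients costs at most a factor $\lambda^{-1}$. By Proposition~\ref{prop_app} and \eqref{R2}, a total of $i$ derivatives on $\zeta_\pm$, $\nu/\lambda$, $\bar F$ and $E/\lambda$ therefore costs at most $C_i\lambda^{-3i-1/2}$. On the other hand, $W_{k-i}\le C_k\lambda^{4i}W_k$, and the quadratic terms carry an extra factor $\Xi\le\lambda$. By the induction hypothesis, \eqref{QV} and \eqref{small},
\[
|\lambda\cZ^\gamma(\zeta_\pm E/\lambda)|+|S^\gamma_\pm|\le C_k\lambda^{1/2}(R+|\eta|)W_k\le C_kmW_k.
\]
For $r>r_3$ these terms are at most $C_k\jb vW_k\le C_kmW_k$. Also $|\cZ^\gamma h^0|\le C_kW_k$. Lemmas~\ref{lem_transport} and~\ref{lem_source} are uniform in $k$, so the same $R_0$ gives
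\[
[h_+]_k+[h_-]_k\le\tfrac12[h]_k+C_k,
\]
and the induction closes. To justify differentiating the backward integral, cut off its source near $t=T$ by a function of $t$. This commutes with $\cZ$, the bounds are uniform in the cutoff, and we pass to the limit.

The bounds carry over to the fixed point. Hence, on compact subintervals of $[0,T)$, all $(x,v)$-derivatives of $f$ decay exponentially in $x$ and $v$. The equation then gives $f\in C^\infty([0,T),\mathcal S(\R^6))$.

\emph{The initial datum.} We have $f(0)=f^{\rm c}+g$, where
\[
f^{\rm c}=A\Big[\chi\big(\chi_0(|\eta|/R_1)\Gamma+\chi_0(\phi)F'\big)+h_-\Big]_{t=0}.
\]
This function is smooth and compactly supported in $\{|x|<1\}\times\R^3$. Where $\phi\ge2$, only the nonnegative first term remains. Where $\phi\le2$ and $r\le r_4$, we have $\chi_0(|\eta|/R_1)=1$, $\Gamma\ge\lambda$ by \eqref{R1}, $|F'|\le\lambda/2$ and $|h_-|\le\lambda/4$. Moreover, $\chi=1$ on the support of $h_-$. Thus $f^{\rm c}\ge0$. Since $A\d x\d v=\d a\d\eta$, its mass is at most $\frac{4\pi}3r_4^3(1+C\sup_{r\le r_4}\lambda)\le\frac{4\pi}3+\varepsilon$. The bound for $\iint\jb v^2f^{\rm c}$ follows from $f^{\rm c}\lesssim A\jb\eta^{-20}$ and $\jb v\le3+|\eta|$.

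\emph{Nonnegativity.} The function $p=f_{\rm neg}$ satisfies
\[
Dp\le2Q^+(f_{\rm pos},p)-pL(f)=2Q(f_{\rm pos},p)+|f|L(p).
\]
On compact subintervals of $[0,T)$ the velocity moments of $|f|$ are bounded uniformly in $x$. By \eqref{cubic} and Gronwall's lemma, $\iint\jb v^3p\d x\d v=0$.

\emph{Properties (i) and (ii).} The set $|x|\le\tau$ corresponds to $r\le1$. There $a=x/\tau$, $c=\tau^2$, $A=\tau^{-9}$ and $\bar F=G$. Moreover, $|h|\lesssim\Xi\jb\eta^{-20}$, and $\Xi=O(\tau^J)$ for every $J$ because $R\to\infty$. This proves (i). Integration over $x$ gives (ii).
\end{proof}

\section{Non-existence of global solutions}\label{sec_non}
We write $f^\#(t,x,v)=f(t,x+tv,v)$.

\begin{definition}\label{def_mild}
A measurable function $f\ge0$ is a \emph{mild solution} of \eqref{IVP} on $[0,T]$ if the following holds.
\begin{enumerate}[(a)]
\item For a.e.\ $(x,v)$ the functions $Q^+(f,f)^\#$ and $(fL(f))^\#$ are integrable on $(0,T)$, and $f^\#(t)=f^0+\int_0^tQ(f,f)^\#\d t'$ for all $t\in[0,T]$.
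\item For all $t\in[0,T]$ we have $\iint f(t)\d x\d v=\iint f^0\d x\d v$ and \eqref{energy}.
\end{enumerate}
\end{definition}

Renormalized solutions in the sense of \cite{DL} satisfy (a). The proof of this in \cite[Section II]{DL} concerns only the transport operator and does not depend on $\alpha$.

\begin{lem}[Weak--strong uniqueness]\label{lem_unique}
Let $f\in C^\infty([0,T'],\mathcal S(\R^6))$ be a nonnegative solution of \eqref{IVP}, and let $\tilde f$ be a mild solution on $[0,T']$ with the same initial datum. Then $\tilde f=f$.
\end{lem}
\begin{proof}
Let $p=(f-\tilde f)_{\rm pos}$ and $\tilde p=(\tilde f-f)_{\rm pos}$. Since $\tilde f\ge f-p\ge0$,
\begin{align}\label{prod}
f(v)f(u)-\tilde f(v)\tilde f(u)\le f(v)p(u)+p(v)f(u).
\end{align}
Hence $Q^+(f,f)-Q^+(\tilde f,\tilde f)\le2Q^+(f,p)$. Where $f>\tilde f$, we also have
\[
\tilde fL(\tilde f)-fL(f)=\tilde fL(\tilde f-f)-pL(f)\le fL(\tilde p)-pL(f).
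\]
Along almost every line, therefore,
\[
Dp\le2Q(f,p)+fL(p+\tilde p).
\]
The right-hand side is integrable against $\jb v^3$, because $p\le f$ and $\tilde f$ has bounded mass and energy. Let $P(t)=\iint\jb v^3p$ and $\tilde P(t)=\iint\jb v^2\tilde p$. By \eqref{cubic},
\[
P(t)\le C\int_0^t(P+\tilde P)\d t'.
\]
The solution $f$ conserves mass and satisfies \eqref{energy} with equality. We subtract these identities from (b) and use \eqref{prod}. This gives
\[
\tilde P(t)=\iint\jb v^2p+\iint\jb v^2(\tilde f-f)\le P(t)+C\int_0^tP\d t'.
\]
Gronwall's lemma yields $P=\tilde P=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_non}]
Let $f^0$, $f$ and $T$ be as in Theorem~\ref{thm_col}, and suppose that $\tilde f$ is a mild solution on $[0,T]$ with datum $f^0$. By Lemma~\ref{lem_unique}, $\tilde f=f$ on $[0,T)$. Let $t_j\uparrow T$. By (a), $f^\#(t_j)\to\tilde f^\#(T)$ almost everywhere. The masses agree by (b), so the convergence holds in $L^1$ by Scheff\'e's lemma. In particular, the functions $f(t_j)$ are uniformly integrable. This contradicts Theorem~\ref{thm_col}(ii), since the measure of $\{|x|\le\tau,\ |v|\le2\}$ tends to zero. So no mild solution exists on $[0,T]$, nor on any longer interval.

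It remains to rescale. For $K,\varrho>0$ the map
\[
f\mapsto f_{K,\varrho}(t,x,v):=K\varrho^3f(Kt/\varrho,Kx,\varrho v)
\]
is a bijection from the mild solutions on $[0,T]$ onto those on $[0,\varrho T/K]$.

For part 1, it suffices to approximate a nonnegative $g_0\in C_c^\infty(\R^6)$ which vanishes near $x=0$. For large $K$ we apply Theorem~\ref{thm_col} to $g(x,v)=K^{-1}g_0(x/K,v)$. Then $f^0_{K,1}=g_0+Kf^{\rm c}(Kx,v)$ belongs to $\mathcal E$, and its distance from $g_0$ in $L^1(\jb v^2\d x\d v)$ is at most $C(\alpha)K^{-2}$.

For part 2, fix a datum $f^0$ from Theorem~\ref{thm_col} with $g=0$, and let $K\ge1$ and $\varrho=K^{-1/2}$. Then $f^0_{K,\varrho}\in\mathcal E$, and the three norms in the statement are $O(K^{s-2})$, $O(K^{-1})$ and $O(K^{-1/2})$. We conclude by taking $K$ large.
\end{proof}

\end{document}
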